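# MODIFIED DIAGONALS AND LAGRANGIAN FIBRATIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove O'Grady's conjecture on the modified diagonal of a hyperkähler variety for all such varieties that carry a nonzero isotropic divisor class. There is no restriction on the dimension or the deformation type. In particular, the conjecture holds for every hyperkähler variety with a Lagrangian fibration, whatever its singular fibers, and for every one of Picard number at least 5.

## 1. Introduction

**1.1.** Let $X$ be a smooth connected complex projective variety with a point $o$. The modified diagonals of Gross and Schoen [13] are the classes
$$\Gamma^m(X,o)=\mathrm{pr}_{1\cdots m,*}\prod_{i=1}^m\bigl(\Delta_{0i}-\mathrm{pr}_i^*[o]\bigr)\in \mathrm{CH}(X^m),$$
where the product is taken on $X\times X^m$. (Chow groups have $\mathbb Q$-coefficients.) Beauville and Voisin [3] showed that $\Gamma^3(X,o)=0$ for a suitable point $o$ on a K3 surface. O'Grady [19] conjectured that $\Gamma^{2n+1}(X,o)=0$ for a suitable point on any hyperkähler variety of dimension $2n$. Some consequences are discussed by Moonen and Yin in [18], Remark 3.8.

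The conjecture has been proved for varieties with an explicit description. O'Grady treated Hilbert schemes of two and three points on a K3 surface, and Voisin [25] treated all such Hilbert schemes. For generalized Kummer varieties and Fano varieties of cubic fourfolds it follows from the multiplicative decompositions of [12], [24] and [11].

Moonen and Yin proved that $\Gamma^{2g+1}$ vanishes on an abelian variety of dimension $g$. O'Grady [19] expected that this could be used for hyperkähler varieties covered by abelian varieties. Even for a fibration, however, a direct application only shows that $\Gamma^{2n+1}$ is supported over a divisor of the base. Our main result settles the fibered case.

**1.2. Theorem.** — *Let $X$ be a complex projective hyperkähler variety of dimension $2n$. Suppose that $\mathrm{NS}(X)$ contains a nonzero class that is isotropic for the Beauville–Bogomolov form. Then there is a point $o\in X$ such that $\Gamma^m(X,o)=0$ in $\mathrm{CH}(X^m)$ for all $m>2n$.*

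The bound is sharp, since for $m\le 2n$ the class is nonzero in cohomology ([18], Theorem 4.1). The hypothesis holds if $X$ has a Lagrangian fibration and, by Meyer's theorem, if the Picard number is at least 5. Such varieties need not belong to a known deformation class. Our method says nothing when $\mathrm{NS}(X)$ is anisotropic, for instance in Picard number one.

**1.3.** We use the SYZ conjecture and the fact that the base of a Lagrangian fibration is $\mathbb P^n$. For the four known deformation types these are published results. In general we rely on the recent preprints [9], [20] and [21]; see 2.2.

The reduction to a fibration is due to Rieß [23], who used it to prove Beauville's weak splitting property under the same hypothesis. The class of $o$ is the zero-cycle studied by Lin [16]. The idea of using a second fibration is taken from Voisin [26].

The proof is an induction over subvarieties stable under translations along the fibers. On each of them we decompose cycles by their weight under multiplication maps, as Moonen and Yin do on an abelian variety. Long products of classes of weight $\ge2$ vanish for reasons of weight. Classes of weight one are removed by an integration by parts. Section 3 provides origins on the singular fibers, Section 4 gives the vanishing needed for the integration by parts, and Section 5 contains the induction.

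## 2. Conventions and some basic properties of Lagrangian fibrations

**2.1.** We write $T$ for a smooth variety of parameters, and $\int_Y$ for push-forward along $Y\times T\to T$. Geometric points have values in the algebraic closure of a finitely generated extension of $\mathbb C$.

In a flat family over a smooth irreducible base, a cycle class that vanishes on the generic fiber vanishes on every geometric fiber. We refer to this as *specialization*. In a projective family, the vanishing locus of a class is a countable union of closed subsets.

Let $A$ be an abelian variety of dimension $a$. We recall some facts from [2], [8] and [15]. The group $\mathrm{CH}(A\times T)$ is the direct sum of subspaces of *weight* $j=0,\dots,2a$, on which $[N]^*=N^j$ and $[N]_*=N^{2a-j}$. The component of weight $0$ is the pull-back of the restriction to the origin. Classes of weight one are additive, $\int_A$ kills all weights other than $2a$, and translations by torsion points act trivially. If $\theta$ is symmetric and ample, then $\theta^a$ is a multiple of $[0]$, and for $\alpha$ of weight one
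$$\int_{u\in A}\theta(u)^{a-1}\,\alpha(u)\,\theta(g+u)=c\cdot\alpha(g),\qquad c\in\mathbb Q^*. \tag{1}$$

**2.2.** Let $q$ denote the Beauville–Bogomolov form. We use the following results.

(a) A nontrivial nef isotropic line bundle on a compact hyperkähler manifold is semiample ([9], [20]). In the projective case the base of the associated Lagrangian fibration is $\mathbb P^n$ ([21], completing work of Hwang). For the known deformation types, see [6], Theorem 1.3.

(b) Birational maps between projective hyperkähler varieties, and reflections in prime exceptional divisors, are induced on $H^2$ by correspondences that are specializations of graphs of isomorphisms ([22], [23]; see also [12]). Such a correspondence gives ring isomorphisms $\mathrm{CH}(X\times T)\cong\mathrm{CH}(X'\times T)$ that commute with $\int$. Its only component dominating a factor is the graph of a birational map.

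Let $f\in \mathrm{NS}(X)$ be a nonzero isotropic class in the closure of the positive cone. Reflections move $f$ into the closed movable cone [23]. By (a), applied to a very general deformation of $(X,f)$, and by semicontinuity, a multiple of $f$ is effective. By [17] it then becomes nef on a birational model. So a composition of correspondences as in (b) carries $f$ to a positive multiple of $\pi^*\mathcal O(1)$, for a Lagrangian fibration $\pi\colon X'\to\mathbb P^n$.

**2.3.** From now on $\pi\colon X\to B=\mathbb P^n$ is a Lagrangian fibration, and $f=\pi^*c_1(\mathcal O(1))$. The map $\pi$ is flat. Let $\sigma$ be the symplectic form and $\eta$ the generic point of $B$.

There is a smooth commutative group scheme $P\to B$ with connected fibers and Lie algebra $\Omega_B$ that acts on $X$, the smooth fibers of $\pi$ being torsors. For this construction, in varying generality, see [1], [14] and [5]. Here is a proof of the form we need.

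Hamiltonian flows give a holomorphic homomorphism $\exp\colon T^*B\to \mathrm{Aut}_{X/B}$. It is an immersion. Otherwise there are coordinates $t_1,\dots,t_n$ at a point of $B$ with $dt_1\in(t_1,\dots,t_n)\,\Omega_X$. By flatness there is an arc in $X$ through that fiber on which $t_2=\dots=t_n=0$ and $t_1\ne0$. On this arc $dt_1$ vanishes to smaller order than $t_1$, a contradiction.

Let $\widehat P$ be the normalization of the closure of $\mathrm{Aut}^0(X_\eta)$ in $\mathrm{Aut}_{X/B}$. For dimension reasons $\exp$ lifts to a local isomorphism $T^*B\to\widehat P$. In the fibers of the smooth locus of $\widehat P\to B$, all orbits of $T^*B$ are open. So the image $P$ of $\exp$ is the union of the identity components of these fibers, which is Zariski open (EGA IV, 15.6.5). The group operations lift to $P$ by normality.

For a geometric point $w$ of $B$, write
$$0\to L_w\to P_w\to A_w\to 0,$$
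with $L_w$ connected affine and $A_w$ an abelian variety. Each character of $L_w$ defines an element of $\mathrm{Pic}^0(A_w)$. Let $\Lambda_w$ be the $\mathbb Q$-span of these elements. The pull-back $\mathrm{CH}(A_w\times T)\to\mathrm{CH}(P_w\times T)$ is surjective, and its kernel is the ideal generated by $\Lambda_w$.

**2.4.** Fix a divisor class $\theta$ with $q(\theta,f)>0$. It is ample on the smooth fibers, as restriction of $H^2(X)$ to such a fiber has rank one. Put $\delta=\deg(\theta^nf^n)$ and
$$o=\delta^{-1}\theta^nf^n\in \mathrm{CH}_0(X),\qquad o_w=\delta^{-1}\theta^n\cap[X_w]\in\mathrm{CH}_0(X_w).$$
Call a point $y\in X_w$ *central* if $[y]=o_w$. A central point has class $o$ on $X$. Let $\mu_y\colon P_w\to X_w$ be the orbit map. On a smooth fiber the central points are those for which $\mu_y^*\theta$ is symmetric, and they form an orbit of the torsion subgroup.

For $x\in\mathrm{CH}(X\times T)$, the class $\mu_y^*x$ depends only on $[y]\in\mathrm{CH}_0(X_w)$. For central $y$ it is therefore the restriction of
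$$\xi(x)=\delta^{-1}\,\mathrm{pr}_*\bigl(\theta^n\cdot \mathrm{act}^*x\bigr)\in\mathrm{CH}(P\times T),$$
where we push forward from $P\times_BX\times T$. We say that $x$ has weight $j$ if $\xi(x)_\eta$ does. Then $[N]^*\xi(x)_w=N^j\xi(x)_w$ for all $w$.

Every class on $P_\eta\times T$ is of the form $\xi(x)_\eta$. Indeed, its push-forward under $\mu_y$, for $y$ central in the geometric generic fiber, does not depend on $y$. So it descends to $X_\eta\times T$, and we extend it to $X\times T$. Hence the ideal
$$I=\Bigl\{x\in \mathrm{CH}(X\times T)\Bigm|\int_X o\cdot x=0\Bigr\}$$
is the span of the classes of positive weight. Our goal is to prove that $I^{2n+1}=0$.

Finally, for $g\in P_w$ put $\log(g)=-\sum_{i=1}^n(1-g)^i/i$ in the group ring. On the geometric generic fiber define $c_j(gy)=\log(g)^j\,o_\eta/j!$ for $y$ central and $0\le j\le n$. By descent and specialization we obtain classes $c_j(y)\in\mathrm{CH}_0(X_w)$ for all $w$ and all $y\in X_w$. They satisfy
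$$[y]=\sum_j c_j(y),\qquad c_0(y)=o_w,\qquad c_1(gy)=c_1(y)+\log(g)\,o_w. \tag{2}$$

## 3. Origins on the singular fibers

**3.1. Proposition.** — *Let $w$ be a geometric point of $B$.*

(i) *Every $P_w$-orbit in $X_w$ contains a central point. A point $y$ is central if and only if $c_1(y)=0$.*

(ii) *The class $\xi(\theta)_w$ is the pull-back of a symmetric ample class $\theta_w$ on $A_w$. All stabilizers of points of $X_w$ are affine.*

(iii) *Every element of $\Lambda_w$ has a nonzero multiple of the form $t_s^*\theta_w-\theta_w$, where $s\in A_w$ is the image of an element of $P_w$ that fixes $o_w$.*

Our data are defined over a countable field, over which the field of definition of $w$ is isomorphic to $\mathbb C$. So in the proof, which occupies this section, we may assume $w\in B(\mathbb C)$.

**3.2.** Choose a finite Galois extension of $\mathbb C(B)$, with group $\mathfrak G$, over which $P_\eta[3]$ and a central point $y_0$ are rational. Choose a smooth projective $\mathfrak G$-model $\rho\colon B'\to B$. Let $B^\circ\subset B$ be the complement of a divisor such that $\pi$ is smooth and $\rho$ is étale over $B^\circ$. We may assume that $\rho^{-1}(B\setminus B^\circ)$ has simple normal crossings.

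The local monodromies are unipotent, so the abelian scheme extends $\mathfrak G$-equivariantly to a semi-abelian scheme $G\to B'$ ([10], V.6.7). Let $V$ be the local system of first homology groups of the smooth fibers, and $\langle\ ,\ \rangle$ its polarization given by $\theta$. We regard local sections of $V$ as periods, that is, as sections of the Lie algebra.

By the Néron property, the identity extends in codimension one to a homomorphism $\iota\colon P_{B'}\to G$. The map of Lie algebras then extends over all of $B'$. Periods of a fiber of $P$ extend to nearby fibers, so they map to periods. Hence $\iota$ is defined everywhere.

The rational map $G\dashrightarrow X$, $u\mapsto uy_0$, pulls $\sigma$ back to a regular form. Contracting with this form and restricting to the zero section, we get the second arrow in a factorization of the natural map:
$$\rho^*\Omega_B\xrightarrow{\ \iota\ }\mathrm{Lie}\,G\longrightarrow\Omega_{B'}. \tag{3}$$

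Specialization of the classes $c_j(uy_0)$ defines classes $c_j(u)$ for all $u\in G$. They are $\mathfrak G$-invariant, and
$$c_j(Nu)=N^jc_j(u),\qquad c_j(\iota g)=\log(g)^j\,o_w/j!\quad(g\in P_w).$$
Write $c=(c_0,\dots,c_n)$ and $F=\rho^{-1}(w)$. For every $b\in F$,
$$c(G_b)=c(X_w). \tag{4}$$
To see this, take a curve through $b$ that meets $\rho^{-1}(B^\circ)$. After finite base change, any point of $X_w$ lies on a section $u(t)y_0$ of $X$, by flatness. A multiple of $u(t)$ extends to a section of $G$, and $G_b$ is divisible. This gives $c(X_w)\subset c(G_b)$. The other inclusion follows from smoothness of $G$ and properness of $X$.

The translations of $G_b$ that preserve $c$ form a countable union of closed subsets. Let $H_b$ be the largest connected algebraic subgroup in this union. It contains the toric part of $G_b$. So $Q_b=G_b/H_b$ is an abelian variety, on which $c$ has countable stabilizer. We shall show that $P_w$ surjects onto $Q_b$.

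**3.3. Lemma.** — *Each irreducible component of $F$ is the image of a smooth projective variety $E$ with the following property. There are an abelian variety $Q$ and a homomorphism $G_E\to Q\times E$, inducing an isogeny $Q_b\to Q$ at every point, such that $c$ is pulled back from $Q$.*

*Proof.* Let $E^\circ$ be a smooth irreducible variety mapping to $F$, over which the toric rank of $G$ is constant. Then $c$ descends to the abelian quotient $\mathcal A\to E^\circ$. Choose a dominant rational map $\mathcal A\dashrightarrow M$ with connected general fibers on which $c$ is constant, with $\dim M$ minimal. By Campana's theorem on quotients by chains [4], it contracts every covering family of irreducible subvarieties on which $c$ is constant.

Fix $b_0\in F$. By (4), some irreducible component of the relation $c(u)=c(u')$ in $\mathcal A\times Q_{b_0}$ dominates $\mathcal A$. Its fibers over $Q_{b_0}$ form a covering family. Hence $\dim M\le\dim Q_{b_0}$.

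Let $\mathcal F$ be the foliation by the fibers over $M$. By homogeneity of the $c_j$ we have $[N]^*\mathcal F=\mathcal F$ for all $N\ne0$. In the geometric generic fiber of $\mathcal A$, consider the locus where $\mathcal F$ is singular or where the rank of $\mathcal F\to T_{E^\circ}$ drops. It is a proper closed subset stable under all $[N]^{-1}$, so it is empty. The Gauss map of the vertical part of $\mathcal F$ is invariant under all $[N]$, so it is constant. The vertical leaves are therefore the cosets of an abelian subvariety $\mathcal H$.

If $E^\circ=\{b\}$, this gives $\dim Q_b=\dim M\le\dim Q_{b_0}$. Thus $\dim Q_b$ is a constant $r$. For general $E^\circ$ we obtain
$$r\le\operatorname{codim}\mathcal H\le\dim M\le r.$$
So $\mathcal F$ surjects onto $T_{E^\circ}$. After shrinking $E^\circ$, it defines a flat connection on $\mathcal A/\mathcal H$. Parallel transport preserves $c$ and commutes with $[2]$, so it is given by isomorphisms of abelian varieties. The monodromy preserves a polarization and is therefore finite. After a finite cover we have $\mathcal A/\mathcal H=Q\times E^\circ$, with $c$ pulled back from $Q$.

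Let $E$ be a smooth compactification mapping to $F$. The rational map from the smooth variety $G_E$ to $Q$ is regular, and $c$ factors through it by specialization. On each fiber the connected kernel lies in $H_b$ and has codimension at most $r$. So it equals $H_b$. ∎

The varieties $E$ together form a proper cover of $F$. It follows that the spaces $H_1(Q_b,\mathbb R)=\mathrm{Lie}\,Q_b$ form a local system $\mathbb H$ on $F$, a quotient of the sheaf of real periods of $G$. It extends equivariantly to $U'=\rho^{-1}(U)$ for a small ball $U$ around $w$. It then descends to a local system on $U^\circ=U\cap B^\circ$.

**3.4. Lemma.** — *This local system on $U^\circ$ is trivial.*

*Proof.* The group $\pi_1(U^\circ)$ is generated by meridians of the boundary branches, all of which pass through $w$. Let $D\subset B'$ be a boundary divisor dominating such a branch, and let $s\in\mathfrak G$ generate its inertia group. The monodromy of the meridian is given by the action of $s$ on $\mathbb H$ along a connected component of $D\cap U'$. By properness this component meets $F$. So it suffices to show that $(s-1)G_b\subset H_b$ for $b\in D\cap F$. By specialization, it suffices to show that $J=(s-1)G_d$ preserves $c$ for general $d\in D$.

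By (3), the image of $\iota$ in $G_d$ has dimension at least $n-1$, and it is fixed by $s$. Thus $\dim J\le1$. Let $u\in G_d$ be fixed by $s$. As $J$ is trivial, $\mathbb G_m$, or an elliptic curve, the map $h\mapsto c(u+h)-c(u)$ is a homomorphism on $J$. It is $s$-invariant and $(s-1)J=J$, so it is zero. Since $J$ and the fixed points generate $G_d$, the lemma follows. ∎

**3.5.** Near $b\in F$ let $t_i$ be equations of the boundary divisors, and $N_i$ the logarithms of monodromy. An integral period $v$ has the form
$$v=\sum_i\frac{\log t_i}{2\pi\sqrt{-1}}\,N_iv+\tilde v,$$
where $\tilde v$ is a holomorphic section of $\mathrm{Lie}\,G$, and $N_iv$ is at $b$ a period of the toric part. Put $g_v=\exp\tilde v(b)\in G_b$. It is well defined modulo the toric part.

**Lemma.** — *Translation by $g_v$ preserves $c$.*

*Proof.* Restrict to a smooth curve through $b$ that meets $\rho^{-1}(B^\circ)$, with parameter $t$ and monodromy logarithm $N$. Put
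$$\chi_t(z)=\exp\Bigl(\frac{\log z}{2\pi\sqrt{-1}}\,Nv(t)\Bigr),\qquad g(t)=\exp\tilde v(t).$$
Then $\chi_0$ is an algebraic cocharacter, and $\chi_t(t)=-g(t)$ for $t\ne0$. Let $u(t)$ be a local section of $G$ with $u(0)$ general. On a bidisc with coordinates $z,z'$, put $t=zz'$ and consider
$$u(t)+\chi_t(z)=u(t)-g(t)-\chi_t(z').$$
The two expressions define a holomorphic map to $G$ outside the origin. Acting on $y_0$, we get a meromorphic map to $X$, which extends meromorphically across the origin by Levi's theorem.

The two axes map into rational curves in $X_w$, possibly constant. On these $c$ takes the values $c(u(0))$ and $c(u(0)-g_v)$. Resolving the indeterminacy connects the two curves by a tree of rational curves in $X_w$. So the two values agree. By specialization this holds for all $u(0)$. ∎

**3.6.** *Proof of Proposition 3.1.* (i) For $b'\in F$ near $b$, let $\nu(v)$ be the image of $\tilde v(b')$ in $\mathrm{Lie}\,Q_{b'}=\mathbb H_{b'}$. The periods $N_iv$ map to zero in $\mathbb H$, so this is independent of all choices, including that of $b$. By 3.5, $\exp\nu(v)$ preserves $c$. On a variety $E$ as in Lemma 3.3, the function $\nu(v)$ is therefore continuous with values in a countable subset of $\mathrm{Lie}\,Q$. Hence it is locally constant.

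After shrinking $U$, these maps glue to an equivariant homomorphism $V_{\mathbb R}\to\mathbb H$ on $\rho^{-1}(U^\circ)$. By Lemma 3.4 we obtain a $\pi_1(U^\circ)$-invariant map
$$\nu\colon V_{\mathbb R}\to\mathrm{Lie}\,Q_b$$
that extends the projection of $H_1(G_b,\mathbb R)$.

Let $\lambda$ be a real linear form on $\mathrm{Lie}\,Q_b$ that kills the image of $\mathrm{Lie}\,P_w$. Write $\lambda\circ\nu=\langle v,\cdot\rangle$, with $v$ invariant under $\pi_1(U^\circ)$. Then $v$ is a section of $\Omega_B$ on $U^\circ$. Its pull-back extends to a section of $\mathrm{Lie}\,G$, hence by (3) to a holomorphic form on $U'$. So $v$ is holomorphic on $U$.

Let $\bar G_b$ be the abelian quotient of $G_b$, polarized by $\langle\ ,\ \rangle$. We have just seen that the image $\bar v$ of $v$ in $\mathrm{Lie}\,\bar G_b$ comes from $\mathrm{Lie}\,P_w$. The same holds for $\sqrt{-1}\,\bar v$, so $\langle\bar v,\sqrt{-1}\,\bar v\rangle=0$. Thus $\bar v=0$ and $\lambda=0$. This proves that $G_b=\iota(P_w)+H_b$.

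By (4), for each $y\in X_w$ there is now a $g\in P_w$ with $c_j(y)=\log(g)^jo_w/j!$ for all $j$. Then $[y]=g\cdot o_w$, so $g^{-1}y$ is central. Moreover $g\cdot o_w=o_w$ if and only if $\log(g)o_w=0$.

(ii) We have inclusions $H_1(P_w)\subset H_1(G_b)\subset V$. By strictness of weights, $\iota$ has finite kernel on the toric parts and on the abelian quotients. The class $\xi(\theta)_w$ is symmetric, and its cohomology class is the restriction of $\langle\ ,\ \rangle$. Hence $\theta_w$ is numerically the pull-back of the polarization of $\bar G_b$, and is ample. For any $y$, the class $\mu_y^*\theta$ is cohomologous to $\xi(\theta)_w$ and is trivial on the stabilizer of $y$. So this stabilizer has finite image in $A_w$.

(iii) Up to a multiple, a character of $L_w$ extends to a character $\chi$ of the toric part of $G_b$, given on periods by $\langle v,\cdot\rangle$ for an integral $v$. The map $v\mapsto g_v$ defines the $1$-motive of the limit mixed Hodge structure, and the polarization maps this $1$-motive to its dual ([7], §10; [10], Chapter II). Hence the polarization $\phi\colon\bar G_b\to\mathrm{Pic}^0(\bar G_b)$ sends $g_v$, up to sign, to the extension class of $\chi$.

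Write $g_v=\iota(g)+h$ with $h\in H_b$. By 3.5, $g$ fixes $o_w$. It remains to see that $\phi(h)$ is trivial on $A_w$. Extend $\mu_{y_0}^*\theta$ to $G$. By specialization, its pull-back along $g'\mapsto h+\iota(g')$ is obtained by applying $y\mapsto\mu_y^*\theta$ to the zero-cycle $\sum_j c_j(h)=o_w$. So this pull-back is independent of $h\in H_b$. The homomorphism $h\mapsto\phi(h)|_{A_w}$ therefore has countable image, and is zero. ∎

## 4. Some vanishing results for one-cycles

**4.1.** Fix a geometric point $w$, and put $a=\dim A_w$. The closure of the $L_w$-orbit of a central point consists of central points. By Borel's theorem there is a central point $y$ fixed by $L_w$. Its orbit map factors through $\bar\mu_y\colon A_w\to X_w$.

Let $R\subset A_w$ be the image of the stabilizer of $o_w$. By Proposition 3.1(iii) and polarization:

($*$) every homogeneous polynomial of degree $e$ in $\theta_w$ and $\Lambda_w$ is a linear combination of classes $t_s^*\theta_w^e$ with $s\in R$.

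For $e=a$ such a polynomial is a combination of points of $R$.

Let $x,x'$ be operational Chow classes on $X_w\times T$ that vanish on $o_w$. Here $T$ need not be proper. Define
$$(x,x')_w=\frac a{\deg\theta_w^a}\int_{A_w}\theta_w^{a-1}\cdot\bar\mu_y^*x\cdot\bar\mu_y^*x'\in\mathrm{CH}(T),$$
and put $(x,x')_w=0$ if $a=0$. Both pull-backs vanish at the points of $R$. So by ($*$) we may change either of them by an element of the ideal $(\Lambda_w)$. In particular, $(x,x')_w$ does not depend on $y$.

**4.2. Lemma.** — *Let $Z$ be an integral projective $P_w$-variety of dimension $n$, with an equivariant map $\varphi\colon Z\to X_w$. Call $y\in Z$ central if $\varphi(y)$ is. Let $D\in\mathrm{Pic}(Z)_{\mathbb Q}$ satisfy $\mu_y^*D=\xi(\theta)_w$ for all central $y$. Then there is a smooth projective alteration of $Z$ on which $D^n$ is a combination of points lying over central points, and*
$$n\int_ZD^{n-1}\varphi^*(xx')=\deg(D^n)\cdot(x,x')_w .$$

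*Proof.* Omit $w$ from $P_w$, $L_w$ and $A_w$. The central points form a countable union of closed subsets meeting every orbit. Choose in this union a subvariety that meets the general orbit in a nonempty finite set, and take the closure of its $L$-orbit. Stabilizers are affine, so this closure has dimension $n-a$. Let $W$ be an $L$-equivariant resolution of it. We may replace $Z$ by the alteration $P\times^LW$. Write $p\colon Z\to A$ for the projection.

The restriction of $D$ to $P\times\{y\}$ is independent of $y\in W$. So the pull-back of $D$ to $P\times W$ is the sum of $\theta_w$ and a class on $W$. It follows that $D=p^*\theta_w+h$, where $h$ comes from an $L$-linearized $\mathbb Q$-line bundle on $W$.

On an $L$-stable subvariety $W'\subset W$, this bundle has a semi-invariant rational section. Hence
$$h\cap[P\times^LW']=p^*\ell\cap[P\times^LW']+\sum m_i\,[P\times^LW_i],$$
with $\ell\in\Lambda_w$ and $L$-stable divisors $W_i\subset W'$. Iterating and using ($*$), we find that $D^n$ is a combination of central points. Likewise $D^{n-1}$ is a combination of curves consisting of central points, and of cycles $\bar\mu_{y,*}(\theta_w^{a-1})$ with $y$ central and $L$-fixed.

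A curve of the first kind contributes zero. Indeed, on its normalization $x$ is supported over finitely many points, at which $x'$ vanishes. This finishes the proof if $a=0$.

Let $\gamma$ be the total coefficient of the cycles of the second kind. The displayed formula shows that $p_*(h^i)$ is numerically trivial for $i\ne n-a$. Expanding $D=p^*\theta_w+h$ gives
$$\gamma\deg\theta_w^a=\deg(p^*\theta_w\cdot D^{n-1})=\frac an\deg D^n,$$
and the formula follows. ∎

Summing over the components of $X_w$, we obtain
$$(x,x')_w=\frac n\delta\int_{X_w}\theta^{n-1}xx'. \tag{5}$$
Thus for $x,x'\in I$ the pairing has the same value on all fibers, namely
$$\kappa(x,x')=\frac n\delta\int_Xf^n\theta^{n-1}xx'.$$

From now on we choose $\theta$ isotropic. For instance, take $\theta=2q(f,H)H-q(H)f$ with $H$ ample.

**4.3. Proposition.** — *We have $\kappa(x,x')=0$ for all $x,x'\in I$.*

*Proof.* We first show that $J=\int_Xf^{n-1}\theta^nxx'$ is zero. We may assume that $x$ and $x'$ have weights $i,j\ge1$.

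Let $S$ be a smooth projective curve, finite of degree $\epsilon$ over a general line in $B$, over whose function field there is a central point $y$. Let $Y\subset S\times X\times X$ be the closure of the locus of points $(gy,g^2y)$, with projections $\varphi_1,\varphi_2$ to $X$. Put $D_0=\varphi_1^*\theta$ and $D_1=\frac14\varphi_2^*\theta$, and let $D_s=(1-s)D_0+sD_1$.

By (2) and specialization, $c_1\circ\varphi_2=2\,c_1\circ\varphi_1$ on $Y$. So $\varphi_2$ is central wherever $\varphi_1$ is. Lemma 4.2 therefore applies to $\varphi_1$ and $D_s$, for rational $s$, on every component $Z$ of a fiber of $Y\to S$.

The class $(\varphi_2^*x-2^i\varphi_1^*x)\cap[Y\times T]$ is supported on fibers, and similarly for $x'$. By the first assertion of Lemma 4.2, classes supported on fibers are killed by $D_1^n\cdot\varphi_k^*I$ for $k=1,2$. As $\varphi_2$ has degree $4^n\epsilon$ onto its image,
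$$\epsilon J=\int_YD_1^n\,\varphi_2^*(xx')=2^{i+j}\int_YD_1^n\,\varphi_1^*(xx').$$
Next, $(D_1-D_0)\cap[Y]=\sum m_Z[Z]$ is also supported on fibers. By Lemma 4.2,
$$\int_Y(D_1^n-D_0^n)\,\varphi_1^*(xx')=\kappa(x,x')\int_0^1\sum_Z m_Z\deg(D_s^n\cdot Z)\,ds=\kappa(x,x')\,\frac{\deg D_1^{n+1}-\deg D_0^{n+1}}{n+1}.$$
Both degrees are multiples of $\deg(\theta^{n+1}f^{n-1})$, which vanishes by Fujiki's relation. Hence $J=2^{i+j}J$, and $J=0$.

By 2.2, there is an isomorphism as in 2.2(b) that turns $\theta$ into a multiple of the class of a Lagrangian fibration. We use the image of $f$ as its polarization. The class $o$ and the ideal $I$ are symmetric in $f$ and $\theta$. The vanishing of $J$ for this second fibration says that $\int_X\theta^{n-1}f^nxx'=0$. ∎

**4.4.** Fix $w$ and write $A=A_w$. For $k\ge1$, let $\mathcal W_k\subset\mathrm{CH}(A^k\times T)$ be the span of the classes $l^*\bar\mu_y^*x$. Here $x\in I$, the point $y$ is central and $L_w$-fixed, and $l\colon A^k\to A$ is given by a nonzero integral linear form.

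The space $\mathcal W_k$ is graded by weight and has no component of weight $0$. The class $\theta_w$ is the component of weight $2$ of $\bar\mu_y^*\theta$, so it lies in $\mathcal W_1$. Replacing $y$ by its translates under $R$ and using Proposition 3.1(iii), we see that also $\Lambda_w\subset\mathcal W_1$.

For $a>0$ and $\alpha\in\mathcal W_1$ of weight one, define an operator on $\mathrm{CH}(A\times T)$ by
$$(\partial_\alpha v)(g)=\int_{u\in A}\theta_w(u)^{a-1}\,\alpha(u)\,v(g+u).$$
Only the part of $v(g+u)$ of weight one in $u$ contributes.

**4.5. Corollary.** — *Let $v=\bar\mu_y^*x'$ with $x'\in I$ and $y$ as above. Then $\partial_\alpha v$ lies in the ideal generated by $\mathcal W_1$.*

*Proof.* Modulo $(\Lambda_w)$ we have $\alpha=\bar\mu_y^*x$ for some $x\in I$ of weight one. On $P\times_BX\times T$ put $\tilde x=\mathrm{act}^*x'-\xi(x')$, and define
$$\beta=\mathrm{pr}_*\bigl(\theta^{n-1}\cdot x\cdot\tilde x\bigr)\in\mathrm{CH}(P\times T).$$
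The class $\tilde x$ vanishes on $o_w$. Apply (5), with parameter space $P_w\times T$. It shows that the pull-back of $\partial_\alpha v$ to $P_w\times T$ is a multiple of $\beta_w$.

The restriction of $\beta_\eta$ to the origin is a multiple of $\kappa(x,x')$, hence zero. By 2.4 we have $\beta_\eta=\xi(x'')_\eta$ for some $x''\in I$. By specialization $\beta_w=\mu_y^*x''$. So modulo $(\Lambda_w)$, the class $\partial_\alpha v$ is a multiple of $\bar\mu_y^*x''$. ∎

## 5. Proof of the main theorem

**5.1. Definition.** — Consider the following data:

- an integral projective variety $S$ over $B$, with function field $K$ and corresponding point $w\in B(K)$;
- nonzero linear forms $l_1,\dots,l_r$ on $\mathbb Z^k$ that have rank $k$;
- central points $y_1,\dots,y_r\in X_w(K)$.

Let $P^k$ act on $S\times_BX\times_B\cdots\times_BX$ through the $l_i$. Let $O$ be the orbit of $(y_1,\dots,y_r)$ over $K$, and $Y$ its closure. We call $Y$, with its projections $\varphi_i\colon Y\to X$, a *configuration*.

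Its *size* is the pair $(d,e)$, where $d$ is the dimension of its image in $B$ and $e=\dim Y-k\dim A_w$. We have $e\ge0$ because stabilizers are affine. Sizes are ordered lexicographically.

**5.2. Lemma.** — *Every irreducible closed $P^k$-stable subset $Z\subsetneq Y$ is the image of a configuration of smaller size and of dimension $\dim Z$, compatibly with the $\varphi_i$.*

*Proof.* By Rosenlicht's theorem on generic quotients, $Z$ is the closure of the orbit of a point $z$ over a field $K'$ of transcendence degree $\dim Z-\dim(P^kz)$. Let $w'$ be the image of $z$ in $B$.

If $\sum n_il_i=0$, then $\sum n_i\,c_1\circ\varphi_i$ vanishes on $O$ by (2), and hence at $z$. Over $\overline{K'}$, the classes $c_1(\varphi_iz)$ lie in the image of the homomorphism $g\mapsto\log(g)o_{w'}$, which is a $\mathbb Q$-vector space. They satisfy all linear relations among the $l_i$. So we can translate $z$ to make them all zero.

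By Proposition 3.1(i), the points $\varphi_i(z)$ are then central. Take for the new base a projective model of a finite extension of $K'$ that maps to $S$. Either $d$ decreases, or $d$ and $\dim A_w$ are unchanged and $e$ decreases. ∎

**5.3. Proposition.** — *Let $Y$ be a configuration and $m>\dim Y$. For all $x_1,\dots,x_m\in I$, all indices $i_1,\dots,i_m$ and all $z\in\mathrm{CH}_*(Y\times T)$, we have*
$$\int_Y\varphi_{i_1}^*x_1\cdots\varphi_{i_m}^*x_m\cap z=0 .$$

*Proof.* We use induction on the size $(d,e)$, for all $k$ simultaneously. A class that vanishes on $O\times T$ is supported over a proper closed $P^k$-stable subset of $Y$. Proper surjections induce surjections on rational Chow groups. So Lemma 5.2 and the induction hypothesis give:

($**$) for a configuration of size $(d,e)$ and $m\ge\dim Y$, the integral depends only on the restriction of $z$ to $O\times T$.

We freely replace $K$ by finite extensions.

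*Step 1: reduction to complete orbits.* Let $(y_i')$ be an $L_w^k$-fixed point in the closure $C$ of the $L_w^k$-orbit of $(y_i)$. The $y_i'$ are central and $L_w$-fixed. The stabilizer of $(y_i)$ fixes $C$ pointwise. So we can add the pairs $(l_i,y_i')$ to the data without changing $O$. Call the new projections $\varphi_i'$.

The action defines a morphism $O\times C\to X^r$, and all points of $C$ are rationally equivalent. Hence $\varphi_i^*x=\varphi_i'^*x$ on $O\times T$. By ($**$) we may replace $\varphi_i$ by $\varphi_i'$, one factor at a time.

Now push $z$ forward to the configuration defined by the $y_i'$. If it has smaller size, we are done. So we may assume that all $y_i$ are $L_w$-fixed. Then $O$ is a finite quotient of $A^k$, where $A=A_w$ has dimension $a$, and $e=\dim S$. If $a=0$, the first factor vanishes on $O\times T$ and ($**$) applies. Assume $a>0$.

*Step 2: a multilinear form.* Work over $\bar K$, and let $k$ vary. A *symbol* on $A^k$ is a formal linear combination of triples $(l,y,x)$ as in 4.4. It has a class in $\mathcal W_k$.

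For $z\in\mathrm{CH}(A^k\times T)$ and $m\ge ka+e$ triples $v_1,\dots,v_m$, define
$$\Psi(z;v_1,\dots,v_m)\in\mathrm{CH}(T)$$
as follows. Choose a configuration with $L_w$-fixed points that contains all the pairs $(l,y)$ involved, over a finite extension $K'$ of $K$ over which $z$ is defined. Push $z$ forward to the orbit and extend it to the configuration. Multiply by the classes $\varphi^*x$ given by the triples, integrate, and divide by $[K':K]$.

All these configurations have size $(d,e)$. By ($**$) and the projection formula, $\Psi$ is independent of the choices. We extend it multilinearly to symbols. It is symmetric in the $v_j$.

Let $M\colon A^{k'}\to A^k$ be a surjection given by an integral matrix. Suppose $m\ge ka+e$ and $m+m'\ge k'a+e$. The projection formula for the corresponding map of configurations gives
$$\Psi(z;M^*v_1,\dots,M^*v_m,v_1',\dots,v'_{m'})=\Psi\bigl(M_*(v_1'\cdots v'_{m'}z);v_1,\dots,v_m\bigr). \tag{6}$$
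Take $M=\mathrm{id}$. We see that, for $m>ka+e$, the form $\Psi$ depends only on the classes of the symbols in $\mathcal W_k$. We must show that it is then zero.

*Step 3: classes of weight at least two.* With $M=[N]$, formula (6) gives
$$\Psi(z;[N]^*v_1,\dots,[N]^*v_m)=\Psi([N]_*z;v_1,\dots,v_m).$$
The eigenvalues of $[N]_*$ are $N^j$ with $j\le2ka$. If all $v_j$ have weight at least $2$, their total weight is at least $2m>2ka$. So $\Psi$ vanishes on them.

*Step 4: integration by parts.* Let $\alpha\in\mathcal W_1$ have weight one, and fix $i\le k$. Let $\partial$ be the operator $\partial_\alpha$ acting on the $i$th variable of $A^k$. For $s\in\mathbb Z$, define $M_s\colon A^k\times A\to A^k$ by adding $s$ times the last variable $u$ to the $i$th variable. By (6), applied to a shear of $A^{k+1}$, the element
$$\Psi\bigl(M_s^*z;\,M_s^*v_1,\dots,M_s^*v_m,\,\underbrace{\theta_w(u),\dots,\theta_w(u)}_{a-1},\,\alpha(u)\bigr)$$
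does not depend on $s$.

There are $m+a>(k+1)a+e$ symbols here, so only their classes matter. The pull-backs under $M_s$ are polynomial in $s$, and the linear coefficient is the part of weight one in $u$. Take the coefficient of $s$, and apply (6) to $M_0$. We obtain
$$\Psi(\partial z;v_1,\dots,v_m)+\sum_{j=1}^m\Psi(z\cdot\partial v_j;\,v_1,\dots,\widehat{v_j},\dots,v_m)=0. \tag{7}$$

For a linear form $l$, the class $\partial(l^*v)$ is a multiple of $l^*\partial_\alpha v$. By Corollary 4.5 we can therefore write $\partial v_j=\sum_\nu z_\nu v'_\nu$, with $v'_\nu\in\mathcal W_k$ of pure weight. The $j$th term of (7) is then
$$\sum_\nu\Psi(zz_\nu;v_1,\dots,v'_\nu,\dots,v_m).$$
Put $\Theta=\sum_{j=1}^k\mathrm{pr}_j^*\theta_w\in\mathcal W_k$. By (1) we have $\partial\Theta=c\cdot\mathrm{pr}_i^*\alpha$ with $c\ne0$.

*Step 5: conclusion.* Let $v_1,\dots,v_m$ have pure weights. We prove that $\Psi(z;v_1,\dots,v_m)=0$ for all $z$, by induction on the number of $v_j$ different from $\Theta$.

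If no $v_j$ has weight one, Step 3 applies. Otherwise, as classes of weight one are additive, we may assume $v_1=\mathrm{pr}_i^*\alpha$. Apply (7) to the sequence $\Theta,v_2,\dots,v_m$. Each term in which $\partial$ falls on a copy of $\Theta$ equals $c\cdot\Psi(z;v_1,\dots,v_m)$, and there is at least one such term. All other terms have fewer entries different from $\Theta$, and so they vanish. ∎

**5.4.** *Proof of Theorem 1.2.* First suppose that $X$ has a Lagrangian fibration. A central point of the geometric generic fiber gives a configuration of dimension $2n$, with $k=r=1$, that maps onto $X$. By Proposition 5.3,
$$\int_Xx_1\cdots x_m=0\qquad\text{for all }x_1,\dots,x_m\in I\text{ and }m>2n.$$
The class $o$ is represented by any central point. Take $T=X^m$ and $x_i=\Delta_{0i}-\mathrm{pr}_i^*o$. These classes lie in $I$, and the integral is $\Gamma^m(X,o)$.

In general, 2.2 gives ring isomorphisms $\mathrm{CH}(X\times T)\cong\mathrm{CH}(X'\times T)$, commuting with $\int$, where $X'$ has a Lagrangian fibration. Central points are Zariski dense in $X'$. We can therefore choose one at which the correspondences act as a birational map. It corresponds to a point $o\in X$, and the ideal of classes vanishing at $o$ corresponds to $I$. So the same vanishing holds on $X$. ∎
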